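\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Multilinear decoupling in arbitrary signature]{Multilinear $\ell^2$ decoupling for hypersurfaces of arbitrary signature in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In $\R^n$, we prove multilinear $\ell^2$ decoupling and refined decoupling inequalities at the critical exponent $p=\frac{2(n+1)}{n-1}$ for $C^2$ hypersurfaces with nonzero Gaussian curvature of any signature. This answers a question of Demeter and Wu.
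\end{abstract}

\maketitle

\section{Introduction}

Let $n=d+1\ge2$. For $1\le j\le k$, let
\[
\mathcal S_j=\{(\xi,h_j(\xi)):\xi\in U_j\},
\]
where $U_j\subset\R^d$ is compact and $h_j\in C^2(\R^d)$. Let $R$ be a power of $4$, and let $\theta$ range over the dyadic cubes of side $R^{-1/2}$ that meet $U_j$. We consider sums $F_j=\sum_\theta F_{j,\theta}$ of Schwartz functions with
\[
\operatorname{supp}\widehat{F_{j,\theta}}\subset\{(\xi,\xi_n):\xi\in C_0\theta,\ |\xi_n-h_j(\xi)|\le C_0R^{-1}\},
\]
where $C_0$ is fixed. The $k$-linear $\ell^2$ decoupling inequality is
\begin{equation}\label{eq dec}
\Big\|\prod_{j=1}^k|F_j|^{1/k}\Big\|_{L^p(\R^n)}\le C_\eps R^\eps\prod_{j=1}^k\Big(\sum_\theta\|F_{j,\theta}\|_p^2\Big)^{\frac1{2k}}\qquad\text{for all }\eps>0.
\end{equation}
Demeter and Wu \cite[Section 1.2]{DW} proved it for $n=3$, $k=2$, $p=4$ and transverse pieces of the hyperbolic paraboloid. They raised the following problem.

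\begin{problem}\label{prob}
Extend this inequality to higher dimensions. In particular, prove an $(m+1)$-linear $\ell^2$ decoupling inequality at $p=\frac{2(n+1)}{n-1}$ for the hyperbolic paraboloid in $\R^n$, $n=2m+1$.
\end{problem}

For elliptic surfaces, \eqref{eq dec} holds with $k=1$ by the theorem of Bourgain and Demeter \cite{BD15}. Its refined form is due to Guth, Iosevich, Ou and Wang \cite{GIOW} and to Du and Zhang.

An indefinite quadric contains lines, and the linear inequality fails. If there are $m$ principal curvatures of the less frequent sign, the sharp $\ell^2$ constant at $p=\frac{2(n+1)}{n-1}$ is $R^{\frac m{2(n+1)}}$, up to $R^\eps$ \cite{BD17}. The refined inequality for mixed signature in \cite{BHR} also carries a power loss. Guth, Maldague and Oh \cite{GMO} removed the loss in $\R^3$ by using overlapping flat rectangles, and showed that this remedy is unavailable for $n\ge4$. Oh \cite{Oh} deduced $\ell^p$ decoupling in $\R^{2m+1}$ from the restriction conjecture in $\R^{m+1}$.

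To our knowledge, the multilinear inequality has been known for indefinite surfaces only in $\R^3$, where it has led to restriction and Mizohata--Takeuchi estimates \cite{DW,KW}. Guo, Liu and Xi \cite{GLX} extended its refined form to general negatively curved surfaces. Their key idea is to require nonzero curvature, at both points of a pair, in the direction along which the two tangent planes meet. We take this condition to all dimensions. For $\xi_j\in U_j$, the intersection of the $k$ tangent hyperplanes projects onto
\[
W(\xi_1,\dots,\xi_k)=\{w\in\R^d:w\cdot\nabla h_1(\xi_1)=\dots=w\cdot\nabla h_k(\xi_k)\}.
\]

\begin{definition}[Good tuple]
We call $(\mathcal S_1,\dots,\mathcal S_k)$ \textbf{good} if $\partial_w^2h_j(\xi_j)\ne0$ for every $j$, every $(\xi_1,\dots,\xi_k)\in\prod U_j$, and every nonzero $w\in W(\xi_1,\dots,\xi_k)$.
\end{definition}

Our main result is the following.

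\begin{theorem}\label{thm dec}
Assume that $(\mathcal S_1,\dots,\mathcal S_k)$ is good, that each $\mathcal S_j$ has nonzero Gaussian curvature, and that $k\le\frac{n+1}2$. Then \eqref{eq dec} holds for $2<p\le\frac{2(n+1)}{n-1}$.
\end{theorem}

Good $(m+1)$-tuples exist near every point of the surface, and $m+1\le\frac{n+1}2$. Hence Theorem \ref{thm dec} solves Problem \ref{prob}, and it also covers even $n$ and every signature. The range of $p$ is sharp. For quadrics, goodness is necessary and $m+1$ is the least possible value of $k$; see Proposition \ref{prop sharp}.

We obtain Theorem \ref{thm dec} from a refined inequality that also allows vanishing curvatures. Choose $\xi_\theta\in\theta\cap U_j$ and put
\[
T_\theta=\{(x,t):|x+t\nabla h_j(\xi_\theta)|\le R^{1/2},\ |t|\le R\},
\]
\[
S_j^2=\sum_\theta|F_{j,\theta}|^2*w_{T_\theta},\qquad\mathcal E_j=\sum_\theta\|F_{j,\theta}\|_2^2.
\]
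The averaging weights $w_{T_\theta}$ are defined at the end of this section.

\begin{theorem}\label{thm refined}
Assume that $(\mathcal S_1,\dots,\mathcal S_k)$ is good and that $\dim\ker\nabla^2h_j\le\nu$ on $U_j$ for all $j$. Let
\[
D\ge\max\Big\{k-1,\frac{d+\nu}2\Big\},\qquad p=2+\frac2D.
\]
Then, for every measurable $X\subset\R^n$ and every $\eps>0$,
\begin{equation}\label{eq refined}
\int_X\prod_{j=1}^k|F_j|^{p/k}\le C_\eps R^\eps\prod_{j=1}^k\Big(\sup_XS_j^{p-2}\cdot\mathcal E_j\Big)^{1/k}.
\end{equation}
Moreover, \eqref{eq dec} holds for this $p$.
\end{theorem}

Suppose that $F_j$ is a sum of wave packets $F_T$ of comparable amplitude, at most $M_j$ of which pass near any point of $X$. Then, up to the usual tails, the $j$th bracket in \eqref{eq refined} is $\lesssim M_j^{p/2-1}\sum_T\|F_T\|_p^p$. This is the form of refined decoupling used in \cite{DW,GLX}. The formulation with a square function follows \cite{GMW}.

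The case $k=1$ gives a new proof of the Bourgain--Demeter theorem. Two angularly separated pieces of the light cone form a good pair with $\nu=1$. We therefore also obtain bilinear $\ell^2$ decoupling of the cone into \emph{square} caps at Wolff's bilinear exponent $\frac{2(n+2)}n$ \cite{Wolff}. Our constants depend on the tuple. Unlike \cite{GLX}, we do not track this dependence, and we claim no new linear restriction estimate.

The arguments of \cite{DW,GLX} rest on the line in which two tangent planes meet. When $W$ has higher dimension, a function may be curved in some directions of $W$ and flat in others, and these directions may change with the scale. We therefore treat all scales at once. Write $R=K^{2N}$. At a typical point of $X$, the frequencies that interfere at angular scale $K^{-s}$ span a subspace $V(s)$. The proof has three parts.

First, concentration at spatial scale $K^s$ can occur only in directions of $V(s)$ that are orthogonal to $V(b)$ for the Hessian, unless the time variable is concentrated at scale $K^{s+b}$. This holds for most $b<s$. Second, an algebraic inequality bounds the total dimension of these directions by the number of concentrated time scales, apart from a single null subspace $Z$. Third, goodness makes $Z$ transverse to the other $k-1$ wave packet directions, so the other functions pay for the concentration along $Z$. This last step is our version of the separation of good and bad lines in \cite{GLX}.

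The first part adapts the commutator idea of the high entropy method of Einsiedler and Katok \cite{EK}. The multiscale use of entropy is in the spirit of Hochman and Shmerkin \cite{HS}. The reduction to nearly fixed subspaces comes from Guth's proof of multilinear Kakeya \cite{Guth}. The algebraic inequality is modelled on Clifford's theorem for curves. Apart from standard facts, we use only Szemer\'edi's theorem \cite{Sz}: for fixed $l$, a subset of $\{0,\dots,M\}$ with no $l$-term arithmetic progression has $o(M)$ elements.

\subsection*{Notation}
\begin{enumerate}
\item Implicit constants may depend on $n,k,D,C_0$ and the surfaces. Other dependence is shown by subscripts.
\item For a symmetric convex body $B\subset\R^n$ with norm $\|\cdot\|_B$, we set $w_B(z)=|B|^{-1}(1+\|z\|_B)^{-10n}$. We write $\omega_B$ for the same weight with an arbitrarily large exponent, which may change from line to line.
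\item $\pi_A$ is the orthogonal projection onto $A$, and $[Y]_\rho$ is the dyadic cube of side $\rho$ containing $Y$.
\item $H$ is Shannon entropy and $\mathrm I$ is mutual information. Replacing a variable by one with which it is mutually determined up to $O(1)$ possibilities changes them by $O(1)$. Conditioning on an event of probability $\kappa$ gives a law of relative entropy at most $\log\frac1\kappa$. We often use Jensen's inequality in the form
\begin{equation}\label{eq jensen}
\E\log G(Y)+H(Y)\le\log\sum_yG(y).
\end{equation}
\end{enumerate}

\section{Standard reduction}

We first check that \eqref{eq refined} implies \eqref{eq dec}. Theorem \ref{thm dec} is then the case $\nu=0$ of Theorem \ref{thm refined}.

By a smooth cutoff and the inequalities of H\"older and Minkowski, it suffices to estimate the left side of \eqref{eq dec} on one $R$-ball. Normalize $\sum_\theta\|F_{j,\theta}\|_p^2=1$. Write $F_{j,\theta}=\sum_TF_{j,\theta}\psi_T$, where $\{\psi_T\}$ is a Schwartz partition of unity adapted to boxes $T$ comparable to translates of $T_\theta$, with Fourier support in the dual box. If $c_T$ is the center of $T$, put
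\[
a_T=\sup_z|F_{j,\theta}(z)|(1+\|z-c_T\|_{T_\theta})^{-2n}.
\]
Local constancy gives $\sum_Ta_T^p|T|\lesssim\|F_{j,\theta}\|_p^p$. Packets with $a_T\le R^{-C}$ are negligible on the ball when $C$ is large. Sort the others into $O((\log R)^2)$ classes. In each class $a_T\sim a$, and each of the $\mu$ caps that occur carries $\sim l$ packets. For such a class, $S_j^2\lesssim\mu a^2$ and $\mathcal E_j\lesssim\mu la^2|T|$. Thus $\sup S_j^{p-2}\mathcal E_j\lesssim\mu^{p/2}a^pl|T|\lesssim1$, and \eqref{eq dec} follows.

We turn to \eqref{eq refined}. Let $K$ be a large power of $2$, to be chosen in terms of $\eps$, and put $\lambda=\log K$. Splitting each $F_j$ into $O_K(1)$ pieces, we may assume that $R=K^{2N}$, and that all caps of $F_j$ lie in one dyadic cube of side $K^{-2}$. We may also assume that $N$ is large in terms of $K$.

Fix $j$ and drop it from the notation. A \emph{cube of level $s$} is a dyadic cube $\tau$ of side $K^{-s}$ that meets $U$. Choose $\xi_\tau\in\tau\cap U$, and set
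\[
v_\tau=-\nabla h(\xi_\tau),\quad T_\tau=\{|x-tv_\tau|\le K^s,\ |t|\le K^{2s}\},\quad F_\tau=\sum_{\theta\subset\tau}F_\theta,
\]
\[
A_s(z,\tau)=|F_\tau|^2*w_{T_\tau}(z),\qquad B_s(z,\tau)=\sum_{\tau'\subset\tau}A_{s+1}(z,\tau'),
\]
where $\tau'$ has level $s+1$. The function $A_s(\cdot,\tau)$ is essentially constant, that is, constant up to a bounded factor, on translates of $CT_\tau$. If $\tau'\subsetneq\tau$, then
\begin{equation}\label{eq weight}
|F_{\tau'}|^2*w_{T_\tau}\lesssim|F_{\tau'}|^2*\omega_{T_{\tau'}}*w_{T_\tau}\lesssim|F_{\tau'}|^2*w_{T_{\tau'}}.
\end{equation}
Indeed, let $\rho$ be the ratio of the side lengths. Then $T_\tau\subset C\rho^{-1}T_{\tau'}$ and $|T_{\tau'}|\sim\rho^{d+2}|T_\tau|$. Hence $w_{T_\tau}\lesssim w_{T_{\tau'}}$ outside $T_{\tau'}$, which gives the second inequality.

\begin{lemma}\label{lem slab}
Let $\tau$ have level $s<N$, and let $\Omega$ be a translate of
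\[
\Omega_0=\{|x-tv_\tau|\le CK^{s+1},\ |t|\le CK^{2s}\}.
\]
Let $V\subset\R^d$ be a subspace. Suppose that each $\tau'\subset\tau$ of level $s+1$ either lies within $O(K^{-s-1})$ of a fixed translate of $V$, or satisfies $A_{s+1}(\cdot,\tau')\lesssim K^{-2d}B_s(\cdot,\tau)$ on $\Omega$. Partition $\Omega$ into slabs $\Sigma$ according to $[\pi_V(x-tv_\tau)]_{K^s}$. Then
\[
\sum_\Sigma\sup_\Sigma\frac{A_s(\cdot,\tau)}{B_s(\cdot,\tau)}\lesssim K^{\dim V}.
\]
\end{lemma}

\begin{proof}
Each $A_{s+1}(\cdot,\tau')$ is essentially constant on $\Omega$. By Cauchy--Schwarz and \eqref{eq weight}, cubes of the second kind contribute $O(B_s)$ to $A_s$. Let $G$ be the sum of the remaining $F_{\tau'}$. Its Fourier support lies in a translate of a box dual to the slabs. Fix $z_0\in\Omega$. Local constancy on slabs and local $L^2$ orthogonality give, for every $z'$,
\begin{align*}
\sum_\Sigma\sup_{\Sigma+z'}|G|^2&\lesssim K^{\dim V}|G|^2*\omega_{\Omega_0}(z_0+z')\\
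&\lesssim K^{\dim V}\sum_{\tau'}|F_{\tau'}|^2*\omega_{T_{\tau'}}(z_0+z').
\end{align*}
Integrate against $w_{T_\tau}(z')\,dz'$ and apply \eqref{eq weight}.
\end{proof}

Restoring the index $j$, let $a_{j,s}(z)=\sum_\tau A_s(z,\tau)$. Thus $a_{j,N}=S_j^2$. We have $|F_j|^2\lesssim_Ka_{j,2}\lesssim R^{d/2}a_{j,N}$ and $\sum_{z\in\mathbb Z^n}a_{j,2}(z)\lesssim\mathcal E_j$. So we may replace $X$ by a subset of $\mathbb Z^n$, and the left side of \eqref{eq refined} by $\sum_{z\in X}\prod_ja_{j,2}(z)^{p/2k}$.

By H\"older's inequality, the points where some $a_{j,2}$ is below $R^{-C}\sup_XS_j^2$ make an acceptable contribution. After pigeonholing, $X$ is finite and nonempty, and
\[
a_{j,2}\sim\alpha_j,\qquad a_{j,N}\sim\beta_j\qquad\text{on }X.
\]
Next we pigeonhole and prune the tree of dyadic cubes, from the smallest scale upward. This costs a factor $(C\lambda)^N\le R^\eps$. Afterwards, for $0\le s<N$, every $K^{s+1}$-cube meeting $X$ contains exactly $m_s$ of the $K^s$-cubes meeting $X$. Define
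\[
\Gamma_j=\log\frac{\alpha_j}{\beta_j},\qquad C_j=\log\frac{\mathcal E_j}{\alpha_j\#X},\qquad\Delta_s=\log\frac{K^n}{m_s},\qquad\Delta=\sum_{s=0}^{N-1}\Delta_s.
\]

\begin{prop}\label{prop main}
For every $\eps>0$ there are arbitrarily large $K$ such that the following holds for all large $N$. For each $j$ there is $I\subset\{1,\dots,k\}\setminus\{j\}$ with
\[
\Gamma_j\le(D-\#I)C_j+\sum_{j'\in I}(\Delta-\Gamma_{j'})+\eps N\lambda.
\]
\end{prop}

\begin{proof}[Proof of \eqref{eq refined}, assuming Proposition \ref{prop main}]
We suppress additive errors $O(\eps N\lambda)$. The $K^N$-cubes meeting $X$ have total volume $e^\Delta\#X$, and $a_{j,N}\sim\beta_j$ on them. Since $\int a_{j,N}\lesssim\mathcal E_j$, we get $c_j:=\Delta-\Gamma_j\le C_j$. Put $e_j=\Gamma_j-DC_j$. Then $\Delta-e_j=c_j+DC_j$, so
\[
(D+1)c_j\le\Delta-e_j\le(D+1)C_j.
\]
Choose $j$ with $e_j$ maximal. The proposition gives
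\[
e_j\le\sum_{j'\in I}(c_{j'}-C_j)\le\frac1{D+1}\sum_{j'=1}^k(e_j-e_{j'}).
\]
Hence $\sum_{j'}e_{j'}\le(k-D-1)e_j$. As $k\le D+1$, this gives $\sum_{j'}e_{j'}\le0$ if $e_j\ge0$. The same conclusion is trivial if $e_j<0$. Exponentiating, we obtain
\[
(\#X)^k\prod_j\alpha_j^{1+1/D}\le R^{O(\eps)}\prod_j\beta_j^{1/D}\mathcal E_j.
\]
Since $1+\frac1D=\frac p2$, this is \eqref{eq refined}.
\end{proof}

By symmetry, it remains to prove Proposition \ref{prop main} for $j=1$.

\section{Geometry of null directions and transversality}

We begin with the sharpness statements made in the introduction.

\begin{prop}\label{prop sharp}
Let all the $h_j$ equal $h$, where $\nabla^2h$ has $m$ negative and $d-m\ge m$ positive eigenvalues. Let each $U_j$ have nonempty interior.
\begin{enumerate}
\item Inequality \eqref{eq dec} fails for $p>\frac{2(n+1)}{n-1}$.
\item Suppose that $h$ is quadratic and that $\partial_w^2h=0$ for some nonzero $w\in W(\xi_1,\dots,\xi_k)$, where $\xi_j$ is interior to $U_j$. Then \eqref{eq dec} fails for every $p>2$. This is always the case if $k\le m$.
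\item The graph of $h$ contains good $(m+1)$-tuples near each of its points.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let each $\widehat{F_{j,\theta}}$ be a nonnegative bump of integral $1$. The left side of \eqref{eq dec} is $\gtrsim R^{d/2}$, and the product on the right is $\sim R^{\frac d4+\frac{d+2}{2p}}$.

(2) The vector $\tilde w=(w,w\cdot\nabla h(\xi_j))$ is independent of $j$. The quadric contains the line through $(\xi_j,h(\xi_j))$ in this direction. Take $\widehat\phi\in C_c^\infty$ with $\phi(0)\neq0$, and
\[
F_j(z)=e^{iz\cdot(\xi_j,h(\xi_j))}\phi(z/R)\sum_{0\le l\le cR^{1/2}}e^{ilR^{-1/2}\tilde w\cdot z}.
\]
All the $|F_j|$ are equal, and \eqref{eq dec} fails by the factor $R^{\frac14-\frac1{2p}}$. If $k\le m$, then $\dim W>d-m$, so $W$ contains a null vector.

(3) Let $e_1,\dots,e_m$ be a basis of the negative eigenspace at $\xi_0$. As $\delta\to0$, the space $W(\xi_0,\xi_0+\delta e_1,\dots,\xi_0+\delta e_m)$ tends to the positive eigenspace. Take small neighborhoods of these $m+1$ points.
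\end{proof}

The next lemma is the source of the exponent $\frac d2$.

\begin{lemma}\label{lem clifford}
Let $Q$ be a symmetric bilinear form on $\R^d$, and let $\cT\subset\mathbb Z$ be finite. Let $E_0,\dots,E_M$ be subspaces with $Q(E_i,E_{i'})=0$ whenever $i+i'\notin\cT$. Put $Y=\sum E_i$ and $Z=\{y\in Y:Q(y,Y)=0\}$. Then
\[
\sum_i\dim\big(E_i/(E_i\cap Z)\big)\le\tfrac12\dim(Y/Z)\,(\#\cT+1).
\]
\end{lemma}

\begin{proof}
Passing to $Y/Z$, we may assume that $Z=0$. Let $\mathcal V$ be the space of polynomials $u(\zeta)=\sum u_i\zeta^i$ with $u_i\in E_i$. For $u,u'\in\mathcal V$, the polynomial $Q(u,u')$ lies in $\mathcal Q=\operatorname{span}\{\zeta^l:l\in\cT\}$. Put $q=\#\cT$. By Descartes' rule of signs, evaluations at any $q$ distinct positive numbers form a basis of $\mathcal Q^*$. Hence there are $c_1,\dots,c_{q+1}$, all nonzero, with $\sum_lc_lP(l)=0$ for all $P\in\mathcal Q$.

It follows that $u\mapsto(u(1),\dots,u(q+1))$ maps $\mathcal V$ into a totally isotropic subspace for the nondegenerate form $\bigoplus_lc_lQ$ on $Y^{q+1}$. Such a subspace has dimension at most $\frac12(q+1)\dim Y$. The map is also injective. Indeed, if $u$ is in its kernel, then $Q(u,u')\equiv0$ for all $u'\in\mathcal V$. Taking $u'$ to be a monomial shows that every $u_i$ lies in $Z$.
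\end{proof}

We now bring in goodness. This is the only place where it is used.

\begin{prop}\label{prop algebra}
Let $\xi_j\in U_j$, $v_j=-\nabla h_j(\xi_j)$ and $Q=\nabla^2h_1(\xi_1)$. Let $V_0,\dots,V_M\subset\R^d$ be subspaces, let $\cT\subset\mathbb Z$ be finite, and put
\[
E_i=V_i\cap\bigcap_{i'<i,\ i+i'\notin\cT}(QV_{i'})^\perp.
\]
There are a subspace $Z$ and a set $I\subset\{2,\dots,k\}$ such that the functionals $y\mapsto y\cdot(v_j-v_1)$, $j\in I$, form a basis of $Z^*$, and
\[
\sum_i\dim\big(E_i/(E_i\cap Z)\big)\le(D-\#I)\,\#\cT+o(M).
\]
The error term is uniform in all the data.
\end{prop}

\begin{proof}
We have $Q(E_i,E_{i'})=0$ when $i\ne i'$ and $i+i'\notin\cT$. To handle the diagonal, let
\[
\mathcal A=\{i:Q(E_i,E_i)\ne0,\ 2i\notin\cT\}.
\]
Suppose that $\mathcal A$ contains a progression $i_0+la$, $0\le l\le2d$, with $a>0$. Choose a non-null vector in each $E_{i_0+2la}$, $0\le l\le d$. The sum of any two of these indices lies in $2\cdot\mathcal A$, and hence not in $\cT$. So we have $d+1$ non-null vectors in $\R^d$ that are pairwise $Q$-orthogonal, which is impossible. By Szemer\'edi's theorem, $\#\mathcal A=o(M)$.

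Replace $E_i$ by $0$ for $i\in\mathcal A$, and let $Y,Z$ be given by Lemma \ref{lem clifford}. Every vector of $Z$ is null for $Q$. By goodness, $Z\cap W(\xi_1,\dots,\xi_k)=0$. Thus the functionals $y\cdot(v_j-v_1)$ span $Z^*$, and we can choose $I$. Finally, $Y\subset(QZ)^\perp$ and $\dim QZ\ge\dim Z-\nu$. Therefore
\[
\dim(Y/Z)\le d+\nu-2\dim Z\le2(D-\#I).\qedhere
\]
\end{proof}

\section{Entropy at multiple scales}

In this section $F=F_1$ and $h=h_1$. Let $z=(x,t)$ be uniformly distributed on $X$. Let $\tau_2$ be the cube of level $2$ that carries $F$. Choose $\tau_2\supset\tau_3\supset\dots\supset\tau_N=\theta$ at random by
\[
\PP(\tau_{s+1}=\tau'\mid z,\tau_s)=\frac{A_{s+1}(z,\tau')}{B_s(z,\tau_s)}.
\]
Put $\xi=\xi_\theta$, $v=v_\theta$, $y_b=x-tv_{\tau_b}$ and $g_s=A_s(z,\tau_s)/B_s(z,\tau_s)$. We use the random cells
\[
\cC(s,b)=(\tau_b,[t]_{K^{s+b}},[y_b]_{K^s}),\qquad\cP_s=\cC(s,s),
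\]
\[
\Omega_s=(\tau_s,[t]_{K^{2s}},[y_s]_{K^{s+1}}).
\]

\begin{definition}
Let $V(s)$ be the span of the eigenvectors of $\Cov(K^s\xi\mid\Omega_s)$ with eigenvalue at least $K^{-2d-2}$. The set of \textbf{concentrated time scales} is the random set
\[
\Pi=\{2\le q<N:|t-\E[t\mid\cP_{q+1}]|\le K^{2q}\}.
\]
\end{definition}

By Chebyshev's inequality, every $\tau'$ with $\PP(\tau_{s+1}=\tau'\mid\Omega_s)\ge K^{-2d}$ lies within $O(K^{-s-1})$ of $\E[\xi\mid\Omega_s]+V(s)$. This probability is comparable to $A_{s+1}(\cdot,\tau')/B_s$ on the cell. So Lemma \ref{lem slab} applies on $\Omega_s$ with $V=V(s)$.

\subsection{Two global inequalities}
For $b\le b'$, define
\[
J(s;b,b')=\mathrm I\big(\tau_{b'};\cC(s,b)\mid\cC(s+1,b)\big)=H(\tau_{b'}\mid\cC(s+1,b))-H(\tau_{b'}\mid\cC(s,b)).
\]
This quantity is nonnegative and nondecreasing in $b'$. By telescoping,
\begin{equation}\label{eq Jsum}
\sum_{s=2}^{N-1}J(s;b,b')\le d(b'-b)\lambda.
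\end{equation}
Let $M$ be a large integer, to be chosen in terms of $\eps$. Fix a grid of $O(M^6)$ integers $2=b_0<b_1<\dots$, ending at $N$, with gaps at most $N/M^6$. Write $b^+$ for the least grid point $\ge b$, and put $J(s)=\sum_iJ(s;b_i,b_{i+1})$.

\begin{lemma}\label{lem gain}
We have $\Gamma_1\le\sum_{s=2}^{N-1}(\E\log g_s-J(s))+O(M^6)$.
\end{lemma}

\begin{proof}
Since $A_s(z,\tau_s)=g_sA_{s+1}(z,\tau_{s+1})/\PP(\tau_{s+1}\mid z,\tau_s)$,
\[
\log\alpha_1=\sum_s\E\log g_s+\E\log A_N(z,\theta)+H(\theta\mid z)+O(1).
\]
By the chain rule,
\[
H(\theta\mid z)\le\sum_iH(\tau_{b_{i+1}}\mid\cC(2,b_i))=\sum_iH(\tau_{b_{i+1}}\mid\cC(N,b_i))-\sum_sJ(s).
\]
Let $G(z,\tau)=\sum_{\theta'\subset\tau}A_N(z,\theta')$. For $\theta'\subset\tau_b$, the function $A_N(\cdot,\theta')$ is essentially constant on $\cC(N,b)$. Hence \eqref{eq jensen} gives
\[
\E\log G(z,\tau_{b_{i+1}})+H(\tau_{b_{i+1}}\mid\cC(N,b_i))\le\E\log G(z,\tau_{b_i})+O(1).
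\]
Sum in $i$, and use $G(z,\tau_2)\sim\beta_1$.
\end{proof}

\begin{lemma}\label{lem time}
We have $\E(2\lambda\#\Pi-C_1)_+\lesssim N$.
\end{lemma}

\begin{proof}
Let $\PP(\cP_s)$ be the probability of the observed cell, and set
\[
\mu_s=\frac{K^{(d+2)s}A_s(z,\tau_s)}{\PP(\cP_s)},\qquad\gamma_s=K^{2\cdot\mathbf 1_\Pi(s)}\frac{\mu_s}{\mu_{s+1}}.
\]
We claim that $\E\gamma_s\lesssim1$. Let $P,P'$ be values of $\cP_s,\cP_{s+1}$ that occur together. Their joint probability is $\lesssim\PP(P)A_{s+1}/B_s$, where $A_{s+1}$ and $B_s$ are evaluated on $P$. Therefore
\[
\E\gamma_s\lesssim\sum_{P'}\PP(P')K^{-d-2}\sum_P\sup_{P\cap P'}K^{2\cdot\mathbf 1_\Pi(s)}g_s.
\]
The time interval of $P'$ splits into $K^2$ intervals of length $K^{2s}$. The event $s\in\Pi$ is possible on only $O(1)$ of them. For each interval, the corresponding cells $P$ satisfy $\sum_P\sup_Pg_s\lesssim K^d$, by Lemma \ref{lem slab} with $V=\R^d$. The claim follows, and so $\E\log_+\gamma_s\lesssim1$.

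Now $2\lambda\#\Pi=\sum_s\log\gamma_s+\log(\mu_N/\mu_2)$. We have $\mu_2\gtrsim\alpha_1\#X$ pointwise, while $\E\mu_N\lesssim\sum_\theta\int A_N(\cdot,\theta)\lesssim\mathcal E_1$. This proves the lemma.
\end{proof}

\subsection{Equidistribution in conjugate directions}
The next proposition is the main analytic step. At most scales, resampling the velocity at a fixed point nearly preserves the law. So does resampling the time along a fixed line. The commutator of these two operations is a spatial translation.

Let $\zeta$ be an independent random vector with a fixed smooth density supported in the unit ball. Write $Q_b=\nabla^2h(\xi_{\tau_b})$.

\begin{prop}\label{prop key}
Given $K$ and $\eps_1>0$, there is an integer $\ell\ge2$ such that all but $o(N^2)$ pairs $2\le b<s<N$ have the following property, uniformly in $F$ and $X$.

For each integer $q$ with $|s+b-2q-2\ell|\le1$, there is a variable $\cG$ that determines $\tau_b$ and $[t]_{K^{s+b}}$, such that the conditional density $f_\cG$ of $y_b+K^s\zeta$ given $\cG$ satisfies
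\[
\PP\Big(q\notin\Pi,\ \sup_{e\in V(b),\,|e|\le1}K^{s+1}\|\partial_{Q_be}f_\cG\|_1>\eps_1\Big)\le\eps_1.
\]
Here $\cG$ is a function of $(z,\theta)$ and of an auxiliary independent variable.
\end{prop}

We call such pairs $(s,b)$ \emph{regular}.

\begin{proof}
Put $\Lambda=K^{4\ell}$. For a pair $(q,b)$, let $T=K^{2q+2}$ and $\rho=TK^{-b}$. Let $t_0$ be the left endpoint of $[t]_T$, and set
\[
\bar t=\frac{t-t_0}T,\qquad\bar v=K^b(v-v_{\tau_b}),\qquad\bar y=\frac{y_b}\rho,\qquad\bar y'=\bar y-\bar t\bar v.
\]
Both $\bar t$ and $\bar v$ are bounded. The ratio $r=K^s/\rho$ lies in $[K^{2\ell-3},K^{2\ell-1}]$, so $\Lambda\ge r^2$. Discarding $o(N^2)$ pairs, we may assume that $b\le q$, that $b+8\ell\le N$, and that $b$ is as large as we wish.

\textbf{Step 1: Approximate independence.}
Let $u$ be independent and uniform on $[0,K^{10N})^d$. Define
\begin{align*}
\cG_{q,b}&=(u,\tau_b,[t]_T,[y_b+u]_{\Lambda\rho}),\\
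\cG'_{q,b}&=(u,\tau_b,[t]_T,[x-(t-t_0)v+u]_{\Lambda\rho}).
\end{align*}
For fixed $b$, the variables $\cG_{q,b}$ become finer as $q$ decreases, and $\bar v$ does not depend on $q$. For fixed $q$, the variables $\cG'_{q,b}$ become finer as $b$ increases, and $\bar t$ does not depend on $b$. Martingale differences are orthogonal. Hence, for all but $O_{K,\ell}(N)$ pairs $(q,b)$,
\begin{align*}
\|\E[\psi\mid\cG_{q-4\ell,b}]-\E[\psi\mid\cG_{q,b}]\|_2&\le\Lambda^{-1}&&\text{for }\psi=\bar v_a,\ \bar v_a\bar v_{a'},\\
\|\E[\psi\mid\cG'_{q,b+8\ell}]-\E[\psi\mid\cG'_{q,b}]\|_2&\le\Lambda^{-1}&&\text{for }\psi=\bar t,\ \bar t^{\,2}.
\end{align*}
Fix such a pair and write $\cG=\cG_{q,b}$. Let $\Phi(\cG;\cdot,\cdot)$ be bounded and Lipschitz in its last two arguments, with bounds $O(1)$. We claim that
\begin{align}
\E\big[(\psi-\E[\psi\mid\cG])\,\Phi(\cG;\bar t,\bar y)\big]&=O(\Lambda^{-1})&&(\psi=\bar v_a,\ \bar v_a\bar v_{a'}),\label{eq A}\\
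\E\big[(\psi-\E[\psi\mid\cG])\,\Phi(\cG;\bar v,\bar y')\big]&=O(\Lambda^{-1})&&(\psi=\bar t,\ \bar t^{\,2}).\label{eq B}
\end{align}
The first estimate holds because $\cG_{q-4\ell,b}$ determines $(\bar t,\bar y)$ up to $O(\Lambda^{-1})$. For the same reason, the second holds with $\cG'_{q,b}$ in place of $\cG$.

Now $x-(t-t_0)v=\rho\bar y'+t_0v_{\tau_b}$. Translating $u$ by $-t_0v_{\tau_b}$ modulo $K^{10N}$ does not change its joint law with $(z,\theta)$. So we may use $\cG'=(u,\tau_b,[t]_T,[\rho\bar y'+u]_{\Lambda\rho})$ instead. Since $|\bar y-\bar y'|\lesssim1$, we have $\cG'=\cG$ outside an event of probability $O(\Lambda^{-1})$. The conditional expectations of a bounded variable given $\cG$ and given $\cG'$ then differ by $O(\Lambda^{-1})$ in $L^1$. This proves \eqref{eq B}.

\textbf{Step 2: The commutator.}
Let $t^\circ=\bar t-\E[\bar t\mid\cG]$, $v^\circ=\bar v-\E[\bar v\mid\cG]$ and $\mathbf C=\Cov(\bar v\mid\cG)$. Let $\chi:\R^d\to\R^d$ depend on $\cG$ and satisfy $\|\nabla^l\chi\|_\infty\lesssim r^{-l}$ for $l=0,1,2$.

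Given $\cG$, the point $y^*=\bar y-t^\circ\E[\bar v\mid\cG]$ is a function of $(\bar t,\bar y)$, while
\[
y^*-t^\circ v^\circ=\bar y'+\E[\bar t\mid\cG]\,\bar v
\]
is a function of $(\bar v,\bar y')$. Therefore \eqref{eq A} and \eqref{eq B} give, respectively,
\[
\E[t^\circ v^\circ\cdot\chi(y^*)]=O(r^{-2}),\qquad\E[t^\circ v^\circ\cdot\chi(y^*-t^\circ v^\circ)]=O(r^{-2}).
\]
Subtract these and use Taylor's formula. A bounded change in the argument of $\nabla\chi$ costs $O(r^{-2})$, so
\[
\sum_{a,a'}\E\big[(t^\circ)^2v^\circ_av^\circ_{a'}\,\partial_{a'}\chi_a(\bar y)\big]=O(r^{-2}).
\]
By \eqref{eq A}, we may replace $v_a^\circ v_{a'}^\circ$ by $\mathbf C_{aa'}$. We then change $\bar y$ to $\bar y'$, use \eqref{eq B} to replace $(t^\circ)^2$ by $\Var(\bar t\mid\cG)$, and change $\bar y'$ back to $\bar y$.

Let $\bar f$ be the conditional density of $\bar y+r\zeta$ given $\cG$. Take $\chi(y)=\E_\zeta\Psi(y+r\zeta)$, where $\Psi=\mathbf C\nabla\bar f/|\mathbf C\nabla\bar f|$, with $0/0=0$. Integration by parts gives
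\begin{equation}\label{eq comm}
\E\big[\Var(\bar t\mid\cG)\,\|\mathbf C\nabla\bar f\|_1\big]\lesssim r^{-2}.
\end{equation}

\textbf{Step 3: Lower bounds for the variances.}
Let $c>0$ be small. Since $b\le q$, each of $\cP_{q+1}$ and $\Omega_b$ determines $\tau_b$ and $[t]_T$, and determines $\bar y$ up to $O(1)$. Thus, outside an event of probability $O(\Lambda^{-1})$, the variable $\cG$ agrees with a function of $(u,\cP_{q+1})$, and also with a function of $(u,\Omega_b)$. Conditional expectation minimizes the mean square error, so
\[
\E\big[|\bar t-\E[\bar t\mid\cP_{q+1}]|^2\,\mathbf 1_{\Var(\bar t\mid\cG)\le c}\big]\lesssim c+\Lambda^{-1}.
\]
By the definition of $\Pi$,
\begin{equation}\label{eq tvar}
\PP\big(q\notin\Pi,\ \Var(\bar t\mid\cG)\le c\big)\lesssim K^4(c+\Lambda^{-1}).
\end{equation}
Let $\mathbf P$ be the projection onto the eigenvectors of $\mathbf C$ with eigenvalue at most $c$. The same argument gives
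\[
\E|\mathbf P(\bar v-\E[\bar v\mid\Omega_b])|^2\lesssim c+\Lambda^{-1}.
\]
As $h\in C^2$, we have $\bar v=-Q_bK^b(\xi-\xi_{\tau_b})+o(1)$ as $b\to\infty$. Replace $\mathbf P$ by its $(u,\Omega_b)$-measurable version, use the definition of $V(b)$, and change back. For large $b$, we obtain
\begin{equation}\label{eq vvar}
\E\|\mathbf PQ_b\pi_{V(b)}\|^2\lesssim K^{2d+2}(c+\Lambda^{-1}).
\end{equation}
Finally, $\|\nabla\bar f\|_1\lesssim r^{-1}$. Hence, for $e\in V(b)$ with $|e|\le1$,
\[
K^{s+1}\|\partial_{Q_be}f_\cG\|_1=Kr\|\partial_{Q_be}\bar f\|_1\lesssim\frac{Kr}c\|\mathbf C\nabla\bar f\|_1+K\|\mathbf PQ_b\pi_{V(b)}\|.
\]
By \eqref{eq comm}, the first term has integral $O(K/(c^2r))$ over the event $\Var(\bar t\mid\cG)>c$. Choose $c$ small in terms of $K$ and $\eps_1$, and then choose $\ell$ large. The proposition follows from \eqref{eq tvar}, \eqref{eq vvar} and Markov's inequality.
\end{proof}

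\section{Decoupling estimates}

We now prove Proposition \ref{prop main}. The parameters are chosen in the following order: $M$, a finite set of types, $K$, $\eps_1$, $\ell$, $N$.

\subsection{Entropy deficits}
Fix $s$. Suppose that $K=K_0^L$, where $K_0$ is a power of $2$, and put $\rho_l=K^sK_0^l$. For a random vector $Y$, a variable $\cK$, a subspace $A$, and a $\cK$-measurable unit vector $w$, define
\begin{align*}
\dd(A;Y\mid\cK)&=\lambda\dim A-\sum_{l=0}^{L-1}H\big([\pi_AY]_{\rho_l}\mid[Y]_{\rho_{l+1}},\cK\big),\\
\delta(w;Y\mid\cK)&=\lambda-H\big([Y]_{K^s}\mid[\pi_{w^\perp}Y]_{K^s},[Y]_{K^{s+1}},\cK\big).
\end{align*}
Given $[Y]_{\rho_{l+1}}$, tilting a subspace by a known angle $O(K_0^{-1})$ changes the projection of $Y$ by a known vector plus $O(\rho_l)$. So it changes the corresponding entropy by $O(1)$. We refer to this as \emph{tilting}.

\begin{lemma}\label{lem deficit}
Write $\dd(A)=\dd(A;Y\mid\cK)$.
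\begin{enumerate}
\item If $A'\subset A$, then $\dd(A')-O(L)\le\dd(A)\le\dd(A')+\lambda\dim(A/A')+O(L)$.
\item Let $w$ be a fixed unit vector not orthogonal to $A$. Let $\cK'$ determine $\cK$, and let $w'$ be a $\cK'$-measurable unit vector with $|w'-w|\lesssim K_0^{-1}$. Then
\[
\dd(A)\le\dd(A\cap w^\perp)+\delta(w';Y\mid\cK')+O_{A,w}(L).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Work at resolution $\rho_l$, conditionally on $[Y]_{\rho_{l+1}}$ and $\cK$. The projection $\pi_AY$ determines $\pi_{A'}Y$ up to $O(1)$ possibilities. Given the latter, it takes $O(K_0^{\dim(A/A')})$ values. This proves (1).

For (2), let $A'=A\cap w^\perp$. Then $\pi_{w^\perp}Y$ determines $\pi_{A'}Y$, and the pair $(\pi_AY,\pi_{w^\perp}Y)$ determines $Y$. Hence
\[
H(\pi_AY)\ge H(\pi_{A'}Y)+H(Y\mid\pi_{w^\perp}Y)-O_{A,w}(1).
\]
In the last entropy, condition further on $\cK'$, tilt $w$ to $w'$, and refine the resolution of $\pi_{w'^\perp}Y$ to $K^s$. Summing in $l$ by the chain rule gives (2).
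\end{proof}

\subsection{Sampling the scales}
Let $\eta\in[N/M,2N/M]$ and $\vartheta\in[0,1)$ be uniform and independent of everything else. We write $\E'$ and $\PP'$ for averages over them. Set
\[
s_i=\lfloor\eta(i+\vartheta)\rfloor,\qquad q_l=\lfloor\eta(l+2\vartheta)/2\rfloor-\ell,\qquad\cT=\{l\ge0:q_l\in\Pi\}.
\]
We use only the indices $i$ with $2\le s_i<N$. These satisfy $0\le i\le M$. Note that $\cT\subset[0,3M]$ and $|s_i+s_{i'}-2q_{i+i'}-2\ell|\le1$.

For any function $\varphi$ on $\{2,\dots,N-1\}$,
\begin{equation}\label{eq sample}
\E'\,\eta\sum_i\varphi(s_i)=\sum_s\varphi(s),\qquad\E'\Big|\eta\sum_i\varphi(s_i)-\sum_s\varphi(s)\Big|\lesssim\frac{N\|\varphi\|_\infty}{M^{1/2}}.
\end{equation}
To see this, extend $\varphi$ to a step function on $\R$. As a function of $\vartheta$, the sum $\eta\sum_i\varphi(s_i)$ has Fourier coefficients $\widehat\varphi(2\pi l/\eta)$. By Parseval's identity and averaging in $\eta$, its variance is $\lesssim\frac NM\|\varphi\|_2^2$. The same argument gives, for each value of $(z,\theta)$,
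\begin{equation}\label{eq sampleT}
\E'(\eta\#\cT-2\#\Pi)_+\lesssim NM^{-1/2}.
\end{equation}

For $i\ne i'$, the map $(\eta,\vartheta)\mapsto(\eta(i+\vartheta),\eta(i'+\vartheta))$ is injective and has Jacobian of absolute value at least $N/M$. Thus $\PP'((s_i,s_{i'})=(s,b))\le M^2/N^2$. Call $(\eta,\vartheta)$ \emph{admissible} if all pairs $(s_i,s_{i'})$ with $i'<i$ are regular and
\begin{equation}\label{eq adm}
\sum_{i'<i}J(s_i;s_{i'},s_{i'}^+)\le\frac\lambda M,
\end{equation}
where the sum is over both indices. By \eqref{eq Jsum}, this sum has mean $O(\lambda/M^2)$. Together with Proposition \ref{prop key}, this shows that the sample is admissible with probability $1-O(1/M)$ for large $N$.

We next make the subspaces nearly deterministic. Let $\xi_j$ be the marked point of the level $2$ cube carrying $F_j$. The data
\[
\big((\xi_j)_{j\le k},\ (V(s_i))_{0\le i\le M},\ \cT\big),
\]
with the zero subspace at unused indices, lie in a compact space that does not depend on $K$ or $N$. To each point $\sigma$ of this space, Proposition \ref{prop algebra} attaches $Q,v_j,V_i,E_i,Z$ and $I$. These fix in advance the finitely many subspaces and vectors to which Lemma \ref{lem deficit} will be applied. Choose $K_0=K_0(\sigma)$ so large that every error $O_\sigma(M^6L)$ below is at most $\lambda/M$. This is possible because $\lambda=L\log K_0$.

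Consider the neighborhood of $\sigma$ in which $\cT$ and the dimensions are unchanged, while the subspaces, the gradients $\nabla h_j(\xi_j)$ and the Hessian $\nabla^2h_1(\xi_1)$ move by less than $K_0^{-1}$. Choose a finite subcover, with $\mathcal N$ members. The \emph{type} $\sigma$ is the center of the first member containing the data. It is a random variable with at most $\mathcal N$ values.

We take $K$ to be a large common power of the numbers $K_0(\sigma)$. In particular, $M^7\log\mathcal N\le\lambda$, and $|Q_b-Q|\lesssim K_0^{-1}$ for all $b\ge2$.

\subsection{The estimate at one scale}
For $2\le j\le k$, put
\[
\varphi_j(s,z)=\Delta_s-\log_+\frac{a_{j,s}(z)}{a_{j,s+1}(z)}.
\]
Lemma \ref{lem slab} gives $|\varphi_j|\lesssim\lambda$. For $z\in X$, telescoping gives
\begin{equation}\label{eq phi}
\sum_{s=2}^{N-1}\varphi_j(s,z)\le\Delta-\Gamma_j+O(1).
\end{equation}

\begin{prop}\label{prop scale}
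Fix an admissible sample, and let $s=s_i$. Then
\[
\E\log g_s-J(s)\le\E\Big[\lambda\dim\big(E_i/(E_i\cap Z)\big)+\sum_{j\in I}\varphi_j(s,z)\Big]+O(\lambda/M).
\]
\end{prop}

\begin{proof}
We condition on the type $\sigma$ and average over it at the end. The expectation $\E_\sigma$ and all entropies below refer to the conditioned law. For $2\le b\le s$, write
\[
\cK_b=(\tau_b,[t]_{K^{s+b}}),\qquad\dd_b(A)=\dd(A;y_b\mid\cK_b).
\]
We start at $b=s$ with $A=V_i$. We then lower $b$ to $2$, shrinking $A$ to $E_i$ on the way.

\textbf{Step 1: The finest caps.}
Lemma \ref{lem slab} and \eqref{eq jensen} give
\[
\E_\sigma\log g_s\le\lambda\dim V_i-H\big([\pi_{V(s)}y_s]_{K^s}\mid\Omega_s\big)+O(1).
\]
Expand the entropy by the chain rule along the scales $\rho_l$. In the $l$th term, condition further on $[y_s]_{\rho_{l+1}}$ and tilt $V(s)$ to $V_i$. This yields
\[
\E_\sigma\log g_s\le\dd_s(V_i)+O(L).
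\]

\textbf{Step 2: Passing to larger caps.}
Let $2\le b\le b'\le s$. Given $\tau_{b'}$ and $[t]_{K^{s+b}}$, the difference $y_{b'}-y_b$ is known up to $O(K^s)$. Hence
\[
\dd_{b'}(A)\le\dd(A;y_b\mid\cK_b,\tau_{b'})+O(L).
\]
Removing $\tau_{b'}$ changes the $l$th entropy by at most $\mathrm I([y_b]_{\rho_l};\tau_{b'}\mid[y_b]_{\rho_{l+1}},\cK_b)+O(1)$. By the chain rule,
\begin{equation}\label{eq coarser}
\dd_{b'}(A)\le\dd_b(A)+\mathrm I\big([y_b]_{K^s};\tau_{b'}\mid[y_b]_{K^{s+1}},\cK_b\big)+O(L).
\end{equation}
The average over $\sigma$ of this mutual information is at most $J(s;b,b')+\log\mathcal N$.

\textbf{Step 3: Removing conjugate directions.}
Let $b=s_{i'}$, where $i'<i$ and $i+i'\notin\cT$. Suppose that $e\in V_{i'}$ is a unit vector with $Qe$ not orthogonal to $A$, and let $w=Qe/|Qe|$. Apply Proposition \ref{prop key} with $q=q_{i+i'}$. The type forces $q\notin\Pi$.

Put $\kappa=\PP(\sigma\mid\cG)$. Call a value of $\cG$ \emph{usable} if $\kappa\ge\eps_1^{1/2}$ and there is a unit vector $w'$ with
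\[
|w'-w|\lesssim_\sigma K_0^{-1},\qquad K^{s+1}\|\partial_{w'}f_\cG\|_1\lesssim_\sigma\eps_1.
\]
Outside the exceptional event of Proposition \ref{prop key}, the direction of $Q_b\pi_{V(b)}e$ is such a vector. So the unusable pairs $(\sigma,\cG)$ have total probability at most $\eps_1+\mathcal N\eps_1^{1/2}$. For them we take $w'=w$ and use the trivial bound $\delta\le\lambda$.

Fix a usable value. Let $Y$ have density $f_\cG$, and let $U$ be independent and uniform on $[0,K^{s+1}]$. The density $\tilde f$ of $Y+Uw'$ satisfies $\|\tilde f-f_\cG\|_1\lesssim_\sigma\eps_1$. The density of $y_b+K^s\zeta$ given $(\sigma,\cG)$ is at most $f_\cG/\kappa$. After we discard mass $O_\sigma(\eps_1^{1/2})$ and normalize, it is at most $2\tilde f/\kappa$. It is then the density of $Y+Uw'$ conditioned on an event of probability at least $\kappa/2$.

Under this conditioning, $H([U]_{K^s}\mid Y)\ge\lambda-\log(2/\kappa)$. Given $Y$, the two cubes on which we condition in the definition of $\delta$ take $O(1)$ values. Moreover, $[Y+Uw']_{K^s}$ determines $[U]_{K^s}$ up to $O(1)$ possibilities. Conditional entropy is concave in the law, and the noise $K^s\zeta$ changes it by $O(1)$. Therefore this value of $\cG$ contributes at most
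\[
\log(1/\kappa)+O(1)+O_\sigma(\eps_1^{1/2})\lambda
\]
to $\delta(w';y_b\mid\cG)$.

Since $\E\log(1/\kappa)\le\log\mathcal N$, the average of $\delta(w';y_b\mid\cG)$ over $\sigma$ is $O(\lambda/M^2)$ once $\eps_1$ is small. As $\cG$ determines $\cK_b$, Lemma \ref{lem deficit}(2) applies. After at most $d$ applications, we have replaced $\dd_b(A)$ by $\dd_b(A\cap(QV_{i'})^\perp)$. The cost is $O_\sigma(L)$, plus a term of average $O(\lambda/M^2)$.

\textbf{Step 4: Iteration.}
Lower $b$ from $s$ to $2$ through all grid points and all $s_{i'}$ below $s$. Use \eqref{eq coarser} for each move, and Step 3 at each $s_{i'}$ with $i+i'\notin\cT$. Each grid interval contains at most one sample point. Since $J(s;b,b')$ increases with $b'$, the moves that end at grid points cost at most $J(s)$ in total. The other moves are controlled by \eqref{eq adm}. Thus
\begin{equation}\label{eq down}
\E\log g_s\le J(s)+\E\,\dd_2(E_i)+O(\lambda/M).
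\end{equation}

\textbf{Step 5: The null subspace.}
For $A\subset\R^d$, let $\tilde A=\{(y,-y\cdot v_1):y\in A\}\subset\R^n$. The cube $[z]_{\rho_{l+1}}$ determines $\cK_2$, and determines $[y_2]_{\rho_{l+1}}$ up to $O(1)$ possibilities. By tilting, $\dd_2(A)\le\dd(\tilde A;z)+O(L)$. Lemma \ref{lem deficit}(1) now gives
\[
\dd_2(E_i)\le\lambda\dim\big(E_i/(E_i\cap Z)\big)+\dd(\tilde Z;z)+O(L).
\]
The vectors $(v_j,1)$, $j\in I$, define a basis of $\tilde Z^*$. Let $w_j$ be the unit vector in the direction of $(-\nabla h_j(\xi_j),1)$, formed with the actual marked point $\xi_j$. By Lemma \ref{lem deficit}(2),
\[
\dd(\tilde Z;z)\le\sum_{j\in I}\delta(w_j;z)+O_\sigma(L).
\]

It remains to estimate $\delta(w_j;z)$. Partition a $K^{s+1}$-cube into tubes according to $[\pi_{w_j^\perp}z]_{K^s}$. The function $a_{j,s+1}$ is essentially constant on the cube. The directions of the caps of $F_j$ are within $O(K^{-2})$ of $w_j$. So for each cap of level $s$, these tubes are comparable to the intersections of the cube with the slabs of Lemma \ref{lem slab} for $V=\R^d$. Summing that lemma over the caps gives
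\[
\sum_{\text{tubes}}\sup\max\{1,a_{j,s}/a_{j,s+1}\}\lesssim K^d.
\]
By \eqref{eq jensen},
\[
H\big([\pi_{w_j^\perp}z]_{K^s}\mid[z]_{K^{s+1}}\big)\le d\lambda-\E_\sigma\log_+\frac{a_{j,s}}{a_{j,s+1}}+O(1).
\]
On the other hand, the regularity of $X$ gives
\[
H([z]_{K^s}\mid[z]_{K^{s+1}})\ge\log m_s-\log\frac1{\PP(\sigma)}.
\]
Subtracting, we obtain
\[
\delta(w_j;z)\le\E_\sigma\varphi_j(s,z)+\log\frac1{\PP(\sigma)}+O(1).
\]
Average over $\sigma$ and insert these bounds into \eqref{eq down}.
\end{proof}

\subsection{The proof of Proposition \ref{prop main}}
We write $o(1)$ for a quantity that tends to $0$ as $M\to\infty$, with the later parameters chosen as above. Lemma \ref{lem gain} and \eqref{eq sample} give
\[
\Gamma_1\le\E'\,\eta\sum_i\big(\E\log g_{s_i}-J(s_i)\big)+O(M^6).
\]
Every summand is at most $O(\lambda)$, so the inadmissible samples contribute at most $O(N\lambda/M)$. For admissible samples, apply Proposition \ref{prop scale} and then Proposition \ref{prop algebra}. We get
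\[
\Gamma_1\le\E'\E\Big[(D-\#I)\lambda\eta\#\cT+\sum_{j\in I}\eta\sum_i\varphi_j(s_i,z)\Big]+o(1)N\lambda.
\]
Here $D-\#I\ge0$. For each fixed $(z,\theta)$, use \eqref{eq sampleT} and \eqref{eq sample} to replace $\eta\#\cT$ by $2\#\Pi$, and $\eta\sum_i\varphi_j(s_i,z)$ by $\sum_s\varphi_j(s,z)$. These estimates control positive parts, so the dependence of $I$ on the sample is harmless. Finally, Lemma \ref{lem time} and \eqref{eq phi} give
\[
\Gamma_1\le\E'\E\Big[(D-\#I)C_1+\sum_{j\in I}(\Delta-\Gamma_j)\Big]+o(1)N\lambda.
\]
The bracket now depends only on $I$, so some $I$ attains at least its mean. Taking $M$ large in terms of $\eps$ proves Proposition \ref{prop main}, and with it Theorems \ref{thm refined} and \ref{thm dec}. \qed

\end{document}
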